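\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\Hh}{\mathrm{H}}
\newcommand{\tH}{\widetilde{\mathrm{H}}}
\newcommand{\tphi}{\widetilde{\varphi}}
\DeclareMathOperator{\Amp}{Amp}
\DeclareMathOperator{\at}{at}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Db}{D}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\DMon}{DMon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\HT}{HT}
\DeclareMathOperator{\Mon}{Mon}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\str}{str}
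\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}

\begin{document}

\title{A derived global Torelli theorem for twisted hyperk\"ahler varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Huybrechts--Stellari and Reinecke determined which maps on cohomology come from derived equivalences of twisted K3 surfaces. We extend their criterion to twisted hyperk\"ahler varieties of any dimension and any deformation type with $b_2\geq 5$, provided that the Picard rank is not maximal. Setting aside the standard operators, which only relate birational varieties, a map lifts to an equivalence exactly when it preserves the twisted Hodge structures and is a derived parallel transport operator. We also show that a single non-standard equivalence forces the derived monodromy group to contain an arithmetic subgroup of the LLV group.
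\end{abstract}

\maketitle

\section{Introduction}\label{sect:intro}

Let $X$ be a hyperk\"ahler manifold. The deformation classes of such manifolds have not been classified. Nevertheless, the global Torelli theorem \cite{Ver13,Mar11} describes isomorphisms in all classes at once: a map on cohomology comes from an isomorphism if and only if it is a parallel transport operator, preserves Hodge structures, and sends some K\"ahler class to a K\"ahler class.

For derived categories of twisted K3 surfaces, the condition on K\"ahler classes disappears. Huybrechts and Stellari \cite{HS06} lift every signed (that is, orientation-preserving) Hodge isometry of twisted Mukai lattices to an equivalence. Reinecke, extending \cite{HMS09}, shows that no other isometry lifts \cite[Thms.~A,~B]{Rei19}. The signed isometries are precisely the compositions of parallel transport operators and cohomological Fourier--Mukai transforms. In this form the criterion makes sense in every dimension. Taelman \cite[\S 1.5]{Tae23} introduced the group generated by such operators and noted that, for K3 surfaces and abelian varieties, its Hodge elements are exactly those induced by autoequivalences. We prove the analogous statement for twisted hyperk\"ahler varieties.

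\subsection*{The setup}

A \emph{twisted hyperk\"ahler variety} is a projective hyperk\"ahler manifold $X$ together with a $B$-field $B\in\Hh^2(X,\Q)$. We write $\Db(X,B)$ for the bounded derived category of coherent sheaves twisted by the Brauer class of $B$. The total cohomology $\Hh(X)=\Hh^*(X,\Q)$ has the twisted Hodge decomposition
\[ \Hh(X)_\C=\bigoplus_k \exp(B)\cdot\Bigl(\bigoplus_{p-q=k}\Hh^{p,q}(X)\Bigr). \]
A linear map is \emph{Hodge} if it respects these decompositions. Every equivalence $\Db(X,B)\simeq\Db(X',B')$ has a Fourier--Mukai kernel $P$ \cite{CS07}. The twisted Mukai vector of $P$ defines a Hodge isomorphism $\varphi\colon\Hh(X)\to\Hh(X')$, the \emph{realization} of $\Phi_P$ \cite{HS05}. In this situation we say that $\varphi$ \emph{lifts}.

A \emph{derived parallel transport operator} is a finite composition of parallel transport operators and realizations of equivalences between twisted hyperk\"ahler varieties. The $B$-fields in different factors need not be related. Such operators from $\Hh(X)$ to itself form a group $\DMon(X)$. It contains Taelman's group, whose definition allows neither twists nor a change of deformation class.

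An operator is \emph{standard} if it has the form $\pm\exp(\mu)\circ g$, with $\mu$ an integral class of degree $2$ and $g$ a parallel transport operator. We call $X$ \emph{flexible} if $\Hh(X)$ is the source of a non-standard derived parallel transport operator. This depends only on the deformation class. For example, K3 surfaces and varieties of $\mathrm{K3}^{[n]}$-type or OG10-type are flexible \cite{Mar24,Yu26}.

\subsection*{Our results}

\begin{mainthm}\label{thm:main}
Let $(X,B)$ and $(X',B')$ be twisted hyperk\"ahler varieties with $b_2(X)\geq5$ and $\rho(X)<b_2(X)-2$. Let $\varphi\colon\Hh(X)\to\Hh(X')$ be an isomorphism. Assume that $\varphi$ is not standard or that $X$ is flexible. Then $\varphi$ lifts to an equivalence $\Db(X,B)\simeq\Db(X',B')$ if and only if it is a Hodge derived parallel transport operator.
\end{mainthm}

Thus an equivalence survives on distant deformations, as long as its realization stays Hodge and the Picard rank is not maximal. Moreover, a composition of operators lifts when it is Hodge, even if none of its factors is. For K3 surfaces with $\rho<20$, the criterion is that of \cite[Thm.~B]{Rei19}.

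\begin{maincor}\label{cor:image}
If $X$ is flexible, $b_2(X)\geq 5$, and $\rho(X)<b_2(X)-2$, then the image of $\Aut\Db(X,B)\to\mathrm{GL}(\Hh(X))$ is the group of Hodge elements of $\DMon(X)$.
\end{maincor}

The earlier lifting results that we know in higher dimension concern particular deformation classes. Taelman \cite{Tae23} and Beckmann \cite{Bec23} bound the image in Corollary~\ref{cor:image} for Hilbert schemes of elliptic K3 surfaces. Markman's hyperholomorphic bundles \cite{Mar24} give equivalences in $\mathrm{K3}^{[n]}$-type \cite{KK23}. They lead to the D-equivalence conjecture \cite{MSYZ25} and to a lifting criterion under numerical hypotheses \cite{Zha25}. For the OG10 and generalized Kummer types, see \cite{HaS26,DWZ26}. The hyperholomorphic method starts from an explicit kernel that is a stable vector bundle. Ours applies to arbitrary kernels.

Next we determine the size of $\DMon(X)$. Let $\tH(X)$ be the rational extended Mukai lattice. Let $G(X)\subset\mathrm{GL}(\Hh(X))$ be the connected algebraic group whose Lie algebra is the LLV algebra $\so(\tH(X))$; see \S\ref{subsect:LLV}.

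\begin{mainthm}\label{thm:arith}
Let $X$ be a flexible hyperk\"ahler variety with $b_2(X)\geq5$. Then $\DMon(X)\cap G(X)$ is an arithmetic subgroup of $G(X)$. If moreover $\rho(X)<b_2(X)-2$, then for every $B$ and every lattice $\Lambda\subset\tH(X)$, autoequivalences of $\Db(X,B)$ induce a finite index subgroup of the group of $B$-twisted Hodge isometries of $\Lambda$.
\end{mainthm}

\begin{maincor}\label{cor:finite}
Let $(X,B)$ be a twisted hyperk\"ahler variety with $b_2(X)\geq5$ and any Picard rank. Up to isomorphism, only finitely many hyperk\"ahler varieties $Y$ satisfy $\Db(Y,B_Y)\simeq\Db(X,B)$ for some $B_Y$.
\end{maincor}

Untwisted Fourier--Mukai partners of $X$ are hyperk\"ahler \cite{HN11}, so there are finitely many of them.

For $b_2\geq 5$, Theorem~\ref{thm:main} leaves out two cases. The first is maximal Picard rank, which concerns countably many varieties. Their monodromy orbits are closed, and we do not know how to remove this hypothesis. The second is that of a standard operator in a class that is not flexible. There $X$ and $X'$ are birational, and the statement is a form of the D-equivalence conjecture.

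\subsection*{Outline of the proof of Theorem~\ref{thm:main}}

The kernel of an equivalence is semiregular (\S\ref{subsect:semireg}). From this we deduce that twisted equivalences preserve the LLV algebra (\S\ref{subsect:action}) and extend to every small deformation, projective or not, on which their realization stays Hodge (\S\ref{subsect:local}).

For a kernel of non-zero rank, these deformations fill an open subset of the full period domain. The property that $\varphi$ lifts is invariant under an arithmetic group of monodromy operators. Following Verbitsky \cite{Ver15,Ver17}, we use Ratner's theorem to move a given pair $(X,X')$ into the open set where a lift is known (\S\ref{subsect:transverse}). This works when the ample cones of $X$ and $X'$ match.

In \S\ref{subsect:reduction} we show that every derived parallel transport operator lifts on some deformation, and in \S\ref{subsect:arith} we prove arithmeticity. The latter supplies enough operators to cross all walls of the ample cone (\S\ref{subsect:conclusion}). The idea of crossing a wall by comparing both sides with a third variety is due to \cite{MSYZ25}.

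\subsection*{Notation and conventions}

We work over $\C$. A hyperk\"ahler manifold is a simply connected compact K\"ahler manifold of dimension $2n$ whose holomorphic $2$-forms are spanned by a symplectic form $\sigma$. We write $(\;.\;)$ for the Beauville--Bogomolov form and $\rho$ for the Picard rank. A period is viewed either as the line $\C\sigma$ or as the oriented positive plane spanned by $\operatorname{Re}\sigma$ and $\operatorname{Im}\sigma$. Together with a K\"ahler class, this plane orients the positive $3$-spaces of $\Hh^2(X,\R)$. Parallel transport preserves this \emph{natural orientation}.

\section{Hodge theory of twisted hyperk\"ahler varieties}

\subsection{The extended Mukai lattice}\label{subsect:LLV}

Put $\tH(X)=\Q e\oplus\Hh^2(X,\Q)\oplus\Q f$, where $e$ and $f$ are isotropic, orthogonal to $\Hh^2$, and satisfy $(e.f)=-1$. We use the same letters $e,f$ for all manifolds. We need the following facts about the LLV algebra $\g(X)\subset\End\Hh(X)$; see \cite{LL97,Ver96} and \cite[\S\S2--3]{Tae23}.
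\begin{enumerate}[label={(L\arabic*)}]
\item We have $\g(X)=\so(\tH(X))$. Cup product with $\lambda\in\Hh^2$ corresponds to $e\mapsto\lambda$, $\mu\mapsto(\lambda.\mu)f$, $f\mapsto0$.
\item\label{L2} The operator $W$ that acts by $p-q$ on $\Hh^{p,q}$ lies in $\g(X)_\C$. On $\tH(X)_\C$ it acts by $2$ on $\sigma$, by $-2$ on $\bar\sigma$, and by $0$ on their orthogonal complement. The contraction action on $\Hh(X)_\C$ identifies the $b_2$-dimensional space $\HT^2(X)=\bigoplus_{p+q=2}\Hh^q(X,\wedge^pT_X)$ with the $(-2)$-eigenspace of $\operatorname{ad}W$ in $\g(X)_\C$.
\item\label{L3} The submodule of $\Hh(X)_\C$ generated by $\sigma^n$ is irreducible. Its highest weight is $n$ times that of $\tH(X)_\C$.
\end{enumerate}

\begin{defn}
An isomorphism $\varphi\colon\Hh(X)\to\Hh(X')$ is \emph{admissible} if it conjugates $\g(X)$ to $\g(X')$ and the resulting isomorphism of Lie algebras is induced by a similitude $\tphi\colon\tH(X)\to\tH(X')$ with positive multiplier. It is \emph{filtered} if in addition $\tphi(f)\in\Q f$, and \emph{transverse} if $(\tphi(f).f)\neq0$.
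\end{defn}

The similitude $\tphi$ is unique up to a scalar, and we say that $\varphi$ \emph{induces} it. Standard operators are filtered. By \ref{L2}, an admissible $\varphi$ is Hodge for real $B$-fields $B,B'$ if and only if $\tphi$ maps the \emph{twisted period} $\exp(B)\sigma=\sigma+(B.\sigma)f$ to a multiple of $\exp(B')\sigma'$.

Let $\varphi$ be transverse. There are unique $A\in\Hh^2(X,\Q)$ and $A'\in\Hh^2(X',\Q)$ with
\[ \tphi^{-1}(f)\in\Q\exp(A)e\quad\text{and}\quad\tphi(f)\in\Q\exp(A')e. \]
Set $\varphi_0=\exp(-A')\circ\varphi\circ\exp(A)$. Then $\tphi_0$ exchanges the lines $\Q e$ and $\Q f$, so it restricts to a similitude $\psi\colon\Hh^2(X,\Q)\to\Hh^2(X',\Q)$. We fix the sign of $\psi$ by requiring that it preserve the natural orientations. We call $(A,A',\psi)$ the \emph{data} of $\varphi$.

\begin{lem}\label{lem:data}
A transverse $\varphi$ is Hodge for $B,B'$ if and only if $\psi(\sigma)\in\C\sigma'$ and the classes $B-A$ and $B'-A'$ have type $(1,1)$.
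\end{lem}
\begin{proof}
The map $\tphi_0$ sends $\exp(B-A)\sigma$ to $\psi(\sigma)+c(B-A.\sigma)e$ for some $c\neq0$. This has to be proportional to $\sigma'+(B'-A'.\sigma')f$.
\end{proof}

\subsection{Models and monodromy}

A \emph{model} of $X$ is a hyperk\"ahler manifold $Y$ with a parallel transport operator $g\colon\Hh(X)\to\Hh(Y)$. We often use $g$ to identify the two cohomologies. Assume $b_2(X)\geq5$. We use the following results.
\begin{enumerate}[label={(T\arabic*)}]
\item\label{T1} Every oriented positive plane in $\Hh^2(X,\R)$ is the period of a model. A model is projective if and only if it has a rational $(1,1)$-class of positive square \cite{Huy99}.
\item\label{T2} Fix a period. The K\"ahler cones of the models with this period are the chambers cut out of the positive cone by a locally finite set of walls $\delta^\perp$. Here each $\delta$ is an integral $(1,1)$-class with $-C\leq(\delta.\delta)<0$, and $C$ depends only on the deformation class \cite{Mar11,AV15,AV20}.
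\item\label{T3} Two models $(Y_1,g_1)$ and $(Y_2,g_2)$ with the same period are bimeromorphic. If they share a K\"ahler class, then $g_2g_1^{-1}$ is induced by an isomorphism. On $\Hh^2$ this is \cite[Thm.~1.3]{Mar11}. On the total cohomology it follows from the Torelli theorem for Teichm\"uller space \cite{Ver13,Loo21}.
\item\label{T4} Let $G_0(X)\subset G(X)$ be the connected subgroup with Lie algebra $\so(\Hh^2(X,\Q))$. The monodromy group $\Mon(X)\subset\mathrm{GL}(\Hh(X))$ contains an arithmetic subgroup of $G_0(X)$ \cite[\S\S3,~7]{Ver13}.
\end{enumerate}

\subsection{Orbit closures}

The next lemma and its proof are a variant of \cite[\S\S2--3]{Ver17}. We use Ratner's theorem in the following form \cite{Rat91}, \cite[Prop.~3.2]{Sha91}. Let $\Gamma$ be an arithmetic subgroup of a semisimple $\Q$-group $G$ and let $U\subset G(\R)$ be a connected unipotent subgroup. Then the closure of $\Gamma U$ contains $L(\R)^\circ$, where $L$ is the smallest $\Q$-subgroup with $U\subset L(\R)$.

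\begin{lem}\label{lem:Ratner}
Let $V$ be a rational quadratic space of signature $(3,b-3)$ with $b\geq5$, and let $\Gamma\subset\SO(V)$ be arithmetic. Let $\Pi\subset V_\R$ be an oriented positive plane and $K\subset\Pi^\perp$ an open cone that contains a non-zero isotropic vector. Let $K_1\subset K$ be the set of vectors of square $1$. Then there is $\omega\in K_1$ such that the closure of $\Gamma\cdot(\{\Pi\}\times K_1)$ contains the orbit of $(\Pi,\omega)$ under $\SO\bigl((\Pi\cap V)^\perp_\R\bigr)^\circ$.
\end{lem}
\begin{proof}
Identify $\so(V_\R)$ with $\wedge^2V_\R$. For an isotropic $\eta\in\Pi^\perp$, put $\mathfrak u_\eta=\eta\wedge(\Pi+\R\eta)^\perp$. The unipotent group $U_\eta=\exp\mathfrak u_\eta$ fixes $\Pi$ and preserves the horospheres
\[ \{\omega\in\Pi^\perp \mid (\omega.\omega)=1,\ (\omega.\eta)=\epsilon\}. \]
As $\epsilon\to0^+$, the rays through such a horosphere converge uniformly to the ray of $\eta$. So if $\eta\in K$, there is $\omega$ with $U_\eta\omega\subset K_1$.

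There are countably many rational Lie subalgebras of $\so(V)$. For each of them, containing $\mathfrak u_\eta$ is a Zariski closed condition on $\eta$. The isotropic vectors in $K$ are Zariski dense in the irreducible isotropic cone of $\Pi^\perp$. Hence, for a very general isotropic $\eta\in K$, the smallest rational subalgebra $\mathfrak l$ containing $\mathfrak u_\eta$ contains all $\mathfrak u_{\eta'}$. These span $\so(\Pi^\perp)$.

As a module over $\so(\Pi^\perp)$, we have $\so(V_\R)/\so(\Pi^\perp)=(\Pi\otimes\Pi^\perp)\oplus\so(\Pi)$. So $\mathfrak l_\R$ is the sum of $\so(\Pi^\perp)$, of $\Pi_1\otimes\Pi^\perp$ for some subspace $\Pi_1\subset\Pi$, and possibly of $\so(\Pi)$. Its derived algebra is $\so(\Pi_1\oplus\Pi^\perp)$. Therefore $\Pi_1\oplus\Pi^\perp$ is rational, and its orthogonal complement is a rational subspace of $\Pi$. It follows that $\mathfrak l\supset\so((\Pi\cap V)^\perp)$. Now apply Ratner's theorem to $U_\eta$.
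\end{proof}

\section{Twisted complexes and semiregularity}

\subsection{Twisted complexes and superconnections}\label{subsect:complexes}

Let $M$ be a compact K\"ahler manifold and $b$ a closed real $2$-form with class $B$. On a good cover, write $b=da_j$ and $a_k-a_j=df_{jk}$. We twist sheaves by the \emph{constant} cocycle $\exp 2\pi i(f_{jk}+f_{kl}+f_{lj})$. The functions $\exp(2\pi if_{jk})$ define a smooth twisted line bundle. After tensoring with its inverse, a twisted holomorphic bundle becomes a smooth bundle $E$ with a $\bar\partial$-connection $D$ such that
\begin{equation}\label{eq:MC} D^2=-2\pi i\,b^{0,2}. \end{equation}
The twisted Chern character of \cite{HS05} is $\ch(E)$.

More generally, let $E$ be a graded smooth bundle of finite rank. Let $D$ be a $\bar\partial$-superconnection of total degree $1$ on $\mathcal A^{0,*}(E)$ that satisfies \eqref{eq:MC}. The local operators $D+2\pi i\,a_j^{0,1}$ square to zero. By \cite[\S4]{Blo10}, they define a twisted perfect complex $P$, and the elliptic complex $(\mathcal A^{0,*}(\End E),[D,-])$ computes $\Ext^*(P,P)$. The smooth complex underlying $P$ is $E$ with the $0$-form part of $D$, so the twisted Chern character of $P$ is again $\ch(E)$.

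If $M$ is projective and $B$ is rational, then $P$ is algebraic by GAGA. Conversely, every object of $\Db(M,B)$ arises in this way from a locally free resolution.

Two consequences will be used freely. First, the category and its Chern character depend only on $B^{0,2}$. Second, for an integral class $\mu$, tensoring with a smooth line bundle gives an equivalence $\Db(M,B)\simeq\Db(M,B+\mu)$ with realization $\exp(\mu)$.

\subsection{Fourier--Mukai kernels are semiregular}\label{subsect:semireg}

Since the cocycle is constant, $P$ has an Atiyah class $\at_P\in\Ext^1(P,P\otimes\Omega^1_M)$. If $\nabla$ is a $\partial$-connection on $E$ that preserves the grading, then $\at_P$ is represented by $-R/2\pi i$, where
\[ R=[D,\nabla]+2\pi i\,b^{1,1}. \]
The \emph{semiregularity map} \cite{BF03} is
\[ s_P\colon\Ext^k(P,P)\to\bigoplus_p\Hh^{p+k}(M,\Omega^p_M),\qquad\xi\mapsto\tr(\xi\circ\exp\at_P). \]
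We have $s_P(\mathrm{id})=\exp(-B)\ch(E)$.

Until the end of \S\ref{subsect:filtered}, we fix an equivalence $\Phi_P\colon\Db(X,B)\to\Db(X',B')$ of twisted hyperk\"ahler varieties, with realization $\varphi$. The kernel $P$ lives on $M=X\times X'$ and is twisted by $-B\boxplus B'$. We write $P_x$ for its restriction to $\{x\}\times X'$. Comparing Serre functors shows that $X$ and $X'$ have the same dimension $2n$.

\begin{lem}\label{lem:semireg}
The map $s_P$ is injective, and $\dim\Ext^k(P,P)=b_k(X)=b_k(X')$ for all $k$. In particular, $\Ext^1(P,P)=0$.
\end{lem}
\begin{proof}
Let $\pi\colon M\to X$ be the projection and let $a$ be the component of $\at_P$ along $\pi^*\Omega^1_X$. Compose $\xi\mapsto\tr(\xi\circ\exp a)$ with the projection of $\mathrm R\Gamma(X',\cO)$ onto its top cohomology. This gives a morphism
\[ \mathrm R\pi_*\mathrm R\mathcal{H}om(P,P)\longrightarrow\bigoplus_j\Omega^j_X[j-2n]. \]
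On the derived fiber at $x$, up to non-zero constants, it sends $\xi\in\Ext^{2n-j}(P_x,P_x)$ to the form
\[ (v_1,\dots,v_j)\mapsto\tr\bigl(\xi\circ\kappa(v_1)\circ\dots\circ\kappa(v_j)\bigr), \]
where $\kappa\colon T_xX\to\Ext^1(P_x,P_x)$ is the Kodaira--Spencer map.

As $\Phi_P$ is fully faithful, $\kappa$ extends to an isomorphism of algebras
\[ \wedge^*T_xX=\Ext^*(\cO_x,\cO_x)\simeq\Ext^*(P_x,P_x). \]
The trace is non-zero in degree $2n$ by Serre duality. So our morphism is an isomorphism on every fiber, and hence an isomorphism. Taking cohomology, we find that a K\"unneth component of $s_P$ identifies $\Ext^k(P,P)$ with $\bigoplus_{p+q=k}\Hh^q(X,\Omega_X^{2n-p})$. This space has dimension $b_k(X)$ because $\Omega^{2n-p}_X\simeq\Omega^p_X$. The inverse equivalence, whose kernel is $P^\vee[2n]$, gives the statement for $X'$.
\end{proof}

\subsection{Action on cohomology}\label{subsect:action}

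For untwisted equivalences, the next result is due to Taelman \cite{Tae23}. In the twisted setting it is taken as an assumption in \cite[\S2]{HaS26}.

\begin{prop}\label{prop:LLV}
The realization $\varphi$ is admissible. Hence every derived parallel transport operator is admissible.
\end{prop}
\begin{proof}
Let $N$ be a tubular neighborhood of the diagonal in $M\times M$. The two pullbacks of a constant cocycle to $N$ are canonically cohomologous. Hence
\[ K\mapsto K_P=\mathrm Rp_{2*}(K|_N\otimes^{\mathrm L} p_1^*P) \]
is a functor from the \emph{untwisted} category $\Db(M\times M)$ to complexes of twisted $\cO_M$-modules. It sends $\Delta_*\mathcal F$ to $\mathcal F\otimes P$ and the universal Atiyah class to $\at_P$.

The Hochschild homology $\HH_*(M)$ is Serre dual to $\Ext^*(\cO_\Delta,\Delta_*\omega_M)$, on which $\HH^*(M)$ acts by precomposition. For $\chi\in\Ext^*(P,P)$, let $\tau(\chi)\in\HH_*(M)$ be the functional $\nu\mapsto\int\tr(\nu_P\circ\chi)$. By functoriality,
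\[ \xi\cdot\tau(\mathrm{id})=\tau(\xi_P)\quad\text{for all }\xi\in\HH^2(M). \]
The Hochschild--Kostant--Rosenberg isomorphism is adjoint to the exponential of the universal Atiyah class \cite[\S4]{Cal05}. It therefore identifies $\tau$ with $s_P$. After twisting by $\sqrt{\td_M}$, it identifies the action of $\HH^2(M)$ with the contraction action of $\HT^2(M)$ \cite{CRV12}. With $v=s_P(\mathrm{id})\sqrt{\td_M}$, we obtain
\[ \HT^2(M)\,\lrcorner\,v\subset\sqrt{\td_M}\cdot s_P\bigl(\Ext^2(P,P)\bigr). \]

The class $v$ is the correspondence that defines $\varphi_1=\exp(-B')\circ\varphi\circ\exp(B)$. Each of the three summands of $\HT^2(X)$ acts by operators that are self-adjoint or skew-adjoint for the Poincar\'e pairing. So the left side contains both $\varphi_1\circ\HT^2(X)$ and $\HT^2(X')\circ\varphi_1$. By Lemma~\ref{lem:semireg}, these two spaces have the same dimension as the right side. Thus
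\[ \varphi_1\HT^2(X)\varphi_1^{-1}=\HT^2(X'). \]
By \ref{L2}, the space $\HT^2(X)$ and its complex conjugate generate $\g(X)_\C$. Since $\varphi_1$ is rational, it conjugates $\g(X)$ to $\g(X')$.

As $\varphi_1$ commutes with $W$, it maps $\C\sigma^n$ to $\C\sigma'^n$. By \ref{L3}, the modules $\tH(X)$ and $\tH(X')$ then have the same highest weight, so they are isomorphic over $\Q$. By Schur's lemma, an isomorphism between them is a similitude. It maps $\C\sigma$ to $\C\sigma'$, so its multiplier is positive. Hence $\varphi_1$ and $\varphi$ are admissible.
\end{proof}

\section{Deforming twisted Fourier--Mukai kernels}

\subsection{Deformations over analytic neighborhoods}\label{subsect:local}

Represent $P$ by a pair $(E,D)$ as in \S\ref{subsect:complexes}. A point $t$ near the origin of
\[ \Def(X)\times\Hh^2(X,\R)\times\Def(X')\times\Hh^2(X',\R) \]
determines deformations $(X_t,B_t)$ of $(X,B)$ and $(X'_t,B'_t)$ of $(X',B')$, with real $B$-fields. The following is a semiregularity theorem in the sense of \cite{BF03,Per26}; see also \cite{Tod09,Rie24} for deformations of equivalences. We need it for non-projective manifolds and non-torsion twists, so we give a proof by Kuranishi's method.

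\begin{prop}\label{prop:local}
Let $t$ be sufficiently small and assume that $\varphi$ is Hodge at $t$. Then $E$ underlies a complex $P_t$ on $X_t\times X'_t$, twisted by $-B_t\boxplus B'_t$, with the following properties.
\begin{enumerate}[label={\upshape(\roman*)}]
\item\label{item:Ext} For every $x\in X_t$ we have $\End(P_{t,x})=\C$. The group $\Ext^i(P_{t,x},P_{t,y})$ vanishes unless $0\leq i\leq2n$ and $y$ lies in a finite set depending on $x$.
\item\label{item:equiv} If $X_t$ and $X'_t$ are projective and the $(0,2)$-parts of $B_t$ and $B'_t$ come from rational classes, then $\Phi_{P_t}$ is an equivalence with realization $\varphi$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $b_t$ be a smooth family of closed forms representing $-B_t\boxplus B'_t$. Identify the $(0,1)$-forms on $M_t=X_t\times X'_t$ with those on $M$ by projection. Choose $\bar\partial_t$-superconnections $D'_t$ on $E$, smoothly in $t$, with $D'_0=D$. Let $\mathfrak a^*=\mathcal A^{0,*}(\End E)$, graded by total degree, with differential $\delta=[D,-]$. Fix metrics and let $\delta^*$ be the adjoint of $\delta$. For $a\in\mathfrak a^1$, put
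\[ F(t,a)=(D'_t+a)^2+2\pi i\,b_t^{0,2}\in\mathfrak a^2. \]
The linearization in $a$ at $(0,0)$ of the equation
\[ \delta^*F(t,a)+\delta\delta^*a=0 \]
is the Laplacian on $\mathfrak a^1$. It is invertible because $\Ext^1(P,P)=0$. The implicit function theorem in H\"older spaces gives a solution $a_t$ that tends to $0$ in $C^3$ as $t\to0$. It is smooth by elliptic regularity. Set $D_t=D'_t+a_t$ and $F_t=F(t,a_t)$. The orthogonality of the images of $\delta$ and $\delta^*$, and the Bianchi identity, give
\begin{equation}\label{eq:elliptic} \delta^*F_t=0\quad\text{and}\quad[D_t,F_t]=0. \end{equation}

We claim that $F_t=0$ for all small $t$ at which $\varphi$ is Hodge. Suppose that this fails along a sequence $t\to0$. The system \eqref{eq:elliptic} is a small perturbation of the elliptic system $\delta^*\xi=\delta\xi=0$. By the Schauder estimates, a subsequence of $F_t/\|F_t\|_{C^0}$ converges in $C^1$ to a non-zero harmonic element $\xi\in\mathfrak a^2$.

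Choose $\partial_t$-connections $\nabla_t$ on $E$ that preserve the grading, smoothly in $t$. Give a $(p,q)$-form with values in $\End^kE$ the weight $q-p+k$. Then
\[ (D_t+\nabla_t)^2+2\pi i\,b_t=F_t+R_t+G_t, \]
where the three terms have weights $2$, $0$, and $-2$. The form $R_0$ is the one from \S\ref{subsect:semireg}. By Chern--Weil theory for superconnections, the form
\[ \str\exp\bigl(-(F_t+R_t+G_t)/2\pi i\bigr) \]
is closed and represents $\exp(-[b_t])\ch(E)$. In a monomial of weight $2$, the factor $F_t$ occurs once more often than $G_t$. So the components of type $(p,p+2)$ of this form add up to
\begin{equation}\label{eq:CW} -\tfrac1{2\pi i}\str\bigl(F_t\exp(-R_t/2\pi i)\bigr)+O\bigl(\|F_t\|_{C^0}^2\bigr). \end{equation}
Since $\varphi$ is Hodge at $t$, the class $\exp(-[b_t])\ch(E)$ is a sum of $(p,p)$-classes. Hence \eqref{eq:CW} integrates to zero against all harmonic forms of complementary type on $M_t$. For a smooth family of K\"ahler metrics, these forms vary continuously with $t$. Dividing by $\|F_t\|_{C^0}$ and passing to the limit, we get $s_P(\xi)=0$. This contradicts Lemma~\ref{lem:semireg}. The claim follows, and we let $P_t$ be the complex defined by $(E,D_t)$.

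\ref{item:Ext}. The groups $\Ext^i(P_{t,x},P_{t,y})$ are computed by elliptic complexes that depend continuously on $(t,x,y)$. So their dimensions are upper semicontinuous. For small $t$, compactness shows that they vanish for $i\notin[0,2n]$ and have dimension at most $1$ for $i=0$. They also vanish unless $y$ lies in a small coordinate ball around $x$. The points $y$ where they do not all vanish form a compact analytic subset of this ball, which is finite. Finally, $P_{t,x}\neq0$, since its Mukai vector is the image of the point class under $\varphi$.

\ref{item:equiv}. Let $\Psi$ be the left adjoint of $\Phi_{P_t}$ and put $Q=\Psi(P_{t,x})$. Then
\[ \Hom(Q,\cO_y[i])=\Ext^i(P_{t,x},P_{t,y}). \]
By \ref{item:Ext}, $Q$ has finite support and is locally a complex of free modules in degrees $[-2n,0]$. By the acyclicity lemma, $Q$ is a sheaf. Its Mukai vector does not depend on $t$, so it has length $1$. As $\Hom(Q,\cO_x)\neq0$, we get $Q=\cO_x$. Thus $P_{t,x}$ and $P_{t,y}$ are orthogonal for $x\neq y$. The canonical bundles are trivial, so the twisted Bondal--Orlov--Bridgeland criterion \cite[Thm.~3.2.1]{Cal00} shows that $\Phi_{P_t}$ is an equivalence. Its realization is $\varphi$ because $E$ has not changed.
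\end{proof}

\begin{cor}\label{cor:nontransverse}
Assume that $\varphi$ is not transverse, and write $\tphi(f)=\lambda+sf$. Then $\lambda\in\NS(X')_\Q$. For every small deformation $(X'_t,B'_t)$ on which $\lambda$ has type $(1,1)$, there is a small deformation $(X_t,B_t)$ for which $\varphi$ is Hodge. If $X'_t$ is projective and the $(0,2)$-part of $B'_t$ comes from a rational class, then the same holds for $(X_t,B_t)$, and $\varphi$ lifts.
\end{cor}
\begin{proof}
The twisted period of $(X'_t,B'_t)$ is orthogonal to $\tphi(f)$ exactly when $\lambda$ has type $(1,1)$. This holds at $t=0$. Whenever it holds, the preimage of the twisted period under $\tphi$ has the form $\sigma_t+cf$. This is the twisted period of a small deformation $(X_t,B_t)$.

Under the last hypothesis, the rational vectors orthogonal to $\sigma_t+cf$ form a non-degenerate space $N$ of signature $(2,\rho(X'_t))$ that contains $f$. Hence $\NS(X_t)_\Q=(N\cap f^\perp)/\Q f$ has a positive vector, and $X_t$ is projective. Moreover, $N$ contains a vector $e+B_1+s_1f$. Then $(B_1.\sigma_t)=c$, so $B_t^{0,2}=B_1^{0,2}$. Now apply Proposition~\ref{prop:local}.
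\end{proof}

\subsection{Filtered equivalences}\label{subsect:filtered}

For K3 surfaces, filtered equivalences are studied in \cite{LO15}. The proof below follows \cite{HMS09} in passing to a deformation with very few coherent sheaves.

\begin{prop}\label{prop:filtered}
If the realization $\varphi$ is filtered, then it is standard.
\end{prop}
\begin{proof}
By Corollary~\ref{cor:nontransverse} with $\lambda=0$, we may deform $(X',B')$ freely. Choose $X'_t$ with $\NS(X'_t)=0$. Let $\sigma$ and $\omega$ be a symplectic form and a K\"ahler form on it. Write $(B'_t)^{0,2}=c\bar\sigma$. We claim that for all but countably many $c$, every twisted coherent sheaf on $X'_t$ has finite support.

Let $Z$ be a resolution of a component of the support, of dimension $d>0$. Since $\NS(X'_t)=0$, no proper rational subspace of $\Hh^2(X'_t,\C)$ contains $\sigma$. As $\omega$ restricts non-trivially to $Z$, so does $\sigma$. Thus $d\geq2$ and $\int_Z\sigma\bar\sigma\omega^{d-2}>0$. The pullback of the sheaf to $Z$ has some rank $r>0$. Its determinant gives a smooth line bundle $L$ with $c_1(L)^{0,2}=rc\,\bar\sigma|_Z$. Hence
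\[ \int_Zc_1(L)\,\sigma\,\omega^{d-2}=rc\int_Z\sigma\bar\sigma\,\omega^{d-2}. \]
Both integrals pair a fixed class on $X'_t$ with an integral homology class. So $c$ lies in a countable set, as claimed.

Choose $c$ outside this set. Then each $P_{t,x}$ has finite support. By Proposition~\ref{prop:local}\ref{item:Ext} and \cite[Lem.~4.5]{Huy06}, it is a shifted skyscraper sheaf. As in \cite[Cor.~5.23]{Huy06}, it follows that $P_t$ is a shift of a twisted line bundle on the graph of a holomorphic map $u\colon X_t\to X'_t$. By Proposition~\ref{prop:local}\ref{item:Ext} again, $u$ is finite. It is \'etale because both canonical bundles are trivial, and so it is an isomorphism. Riemann--Roch for the graph \cite{AH62} gives $\varphi=\pm\exp(\mu)\circ u_*$, where $\mu$ is the first Chern class of the underlying smooth line bundle.
\end{proof}

\subsection{Transverse equivalences}\label{subsect:transverse}

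From now on, all hyperk\"ahler manifolds have $b_2\geq5$. This condition is preserved by equivalences, by Lemma~\ref{lem:semireg}. We say that an operator $\Hh(X)\to\Hh(X')$ \emph{lifts somewhere} if it lifts for some projective models of $X$ and $X'$ and some $B$-fields. This property is stable under inversion and under composition with standard operators.

\begin{prop}\label{prop:transverse}
Let $(X,B)$ and $(X',B')$ be twisted hyperk\"ahler varieties with $\rho(X)<b_2(X)-2$. Let $\varphi\colon\Hh(X)\to\Hh(X')$ be transverse and Hodge, with data $(A,A',\psi)$. Assume that $\varphi$ lifts somewhere and that $\psi$ maps some ample class to an ample class. Then $\varphi$ lifts to an equivalence $\Db(X,B)\simeq\Db(X',B')$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:data}, we may use the $B$-fields $A$ and $A'$ on all models. Put $V=\Hh^2(X,\Q)$ and let $\Pi$ be the period of $X$. Since the Picard rank is not maximal, $\dim(\Pi\cap V)\leq1$.

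Take a pair of models on which $\varphi$ lifts. Let $\Delta$ be a small ball around the period of the first one. For $t\in\Delta$, let $Y_t$ and $Y'_t$ be the local deformations of the two models with periods $t$ and $\psi(t)$. By Proposition~\ref{prop:local}, $\varphi$ lifts whenever they are projective. Consider
\[ \mathcal U=\{(t,\omega)\mid t\in\Delta,\ (\omega.\omega)=1,\ \omega\text{ is K\"ahler on }Y_t,\ \psi(\omega)\text{ is K\"ahler on }Y'_t\}. \]
This is an open subset of the space of pairs consisting of a period and an orthogonal unit vector. It is non-empty, because the K\"ahler cones are the positive cones when $\NS(Y_t)=0$.

\smallskip\noindent\textbf{Step 1.} We show that $\varphi$ lifts on $X$ and $X'$ if $\mathcal U$ contains a pair $(t,\omega)$ with $t\supset\Pi\cap V$. This settles the case $\Pi\cap V=0$.

Conjugation by $\varphi_0$ is an isomorphism $G_0(X)\to G_0(X')$ over $\Q$, which we write as $\gamma\mapsto\gamma'$. On $\Hh^2$ we have $\gamma'=\psi\gamma\psi^{-1}$. By \ref{T4}, there is an arithmetic subgroup $\Gamma\subset G_0(X)$ with the following property. For all $\gamma\in\Gamma$, both $\gamma$ and $\gamma'$ are monodromy operators, and the classes $\gamma A-A$ and $\gamma'A'-A'$ are integral.

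Let $K\subset\Hh^{1,1}(X,\R)$ be the open cone of classes whose orthogonal projection to $\NS(X)_\R$ lies in $\Amp(X)\cap\psi^{-1}\Amp(X')$. The complement of $\NS(X)_\R$ in $\Hh^{1,1}(X,\R)$ is non-zero and negative definite. So $K$ contains a non-zero isotropic vector. By \ref{T2}, every $\omega\in K$ of positive square is K\"ahler on $X$, and $\psi(\omega)$ is K\"ahler on $X'$.

The group $\SO((\Pi\cap V)_\R^\perp)^\circ$ acts transitively on the naturally oriented pairs $(t,\omega)$ with $t\supset\Pi\cap V$. By Lemma~\ref{lem:Ratner}, there are therefore $\gamma\in\Gamma$ and $\omega\in K$ with $(\gamma\Pi,\gamma\omega)\in\mathcal U$. Put $t=\gamma\Pi$. By \ref{T3}, the operators $\gamma$ and $\gamma'$ are induced by isomorphisms $X\simeq Y_t$ and $X'\simeq Y'_t$. In particular, $Y_t$ and $Y'_t$ are projective, so $\varphi$ lifts on them. Hence
\[ \gamma'^{-1}\circ\varphi\circ\gamma=\exp(\gamma'^{-1}A'-A')\circ\varphi\circ\exp(A-\gamma^{-1}A) \]
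lifts to an equivalence $\Db(X,\gamma^{-1}A)\simeq\Db(X',\gamma'^{-1}A')$. Both exponents are integral. So $\varphi$ lifts to an equivalence $\Db(X,A)\simeq\Db(X',A')$.

\smallskip\noindent\textbf{Step 2.} Assume $\Pi\cap V=\Q v$ with $v\neq0$. Let $h$ be an ample class with $\psi(h)$ ample. Let $\Delta_h$ be a small ball around $\Pi$ in the period domain of $h^\perp$. For $t\in\Delta_h$, let $X_t$ and $X'_t$ be the local deformations of $X$ and $X'$ with periods $t$ and $\psi(t)$. The classes $h$ and $\psi(h)$ remain ample. By Step~1, $\varphi$ lifts on $X_t$ and $X'_t$ whenever $t\cap V=0$. We claim that it lifts outside a proper analytic subset of $\Delta_h$.

First we make the two families algebraic. Take locally universal polarized families for $X$ and $X'$ over smooth quasi-projective bases. After adding level structures, both period maps land in the same torsion-free arithmetic quotient. They are \'etale, and algebraic by \cite{Bor72}. Taking their fiber product, we realize $\Delta_h$ as a ball in a smooth variety $S$ that carries both families. After an \'etale base change, the classes of $A$ and $A'$ modulo integral classes come from $\mu_m$-gerbes on the total spaces, as in \cite[\S5.2]{Rei19}. All of this is defined over a countable algebraically closed field $k\subset\C$.

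By Baire's theorem, there is $t_1\in\Delta_h$ that is generic over $k$ and satisfies $t_1\cap V=0$. The kernel at $t_1$ and its inverse spread out to a family of equivalences over a smooth $k$-variety $T$ that dominates $S$. Using a normal crossings compactification of $T$ and generic smoothness, we find a dense open $S^\circ\subset S$, defined over $k$, above which $T\to S$ is a topological fiber bundle. The set $\Delta_h\cap S^\circ$ is connected and contains $t_1$. Paths in it lift to $T$, and the Mukai vector of the kernel is locally constant on $T$. So $\varphi$ lifts at every point of $\Delta_h\cap S^\circ$, which proves the claim.

The planes containing $v$ form the fixed locus of an antiholomorphic involution \cite[\S2.3]{Ver17}. This locus passes through $\Pi$, so it is not contained in a proper analytic subset of $\Delta_h$. Hence $\varphi$ lifts at some $t\in\Delta_h$ with $v\in t$. Form $\mathcal U$ from the models $X_t$ and $X'_t$. It contains $(t,h/\sqrt{(h.h)})$, so Step~1 applies.
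\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

\subsection{Initial reduction}\label{subsect:reduction}

We first show that, in a flexible class, every derived parallel transport operator lifts somewhere.

\begin{lem}\label{lem:exists}
Let $\varphi$ be the realization of an equivalence $\Db(X,B)\simeq\Db(X',B')$. If $\varphi$ is not filtered, then some transverse operator with source $\Hh(X)$ lifts somewhere.
\end{lem}
\begin{proof}
We may assume that $\varphi$ is not transverse. After rescaling, $\tphi(f)=\lambda+sf$ with $\lambda\in\NS(X')$ primitive and isotropic. In the spirit of \cite{AV17}, we deform $X'$ to a variety without walls.

Let $d$ be the determinant of $\Hh^2(X',\Z)$ and let $C\in\Z$ be as in \ref{T2}. Choose a prime $\ell\equiv-1\bmod 8(C+|d|)!$. By quadratic reciprocity, $1,\dots,C$ and $|d|$ are non-zero squares modulo $\ell$, while $-1$ is not a square. In $\Hh^2(X',\Z)/\ell$, the class $\lambda$ lies in an isotropic plane $I=\langle\lambda,\bar x\rangle$. The form on $I^\perp/I$ represents $1$. Indeed, it has rank at least $2$ if $b_2\geq6$, and it has discriminant $d=|d|$ if $b_2=5$. Pick $\bar y\in I^\perp$ of square $1$.

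By weak approximation, we can lift $\bar x,\bar y$ to $\ell$-integral rational classes $x,y$ such that $N=\langle\lambda,x,y\rangle_\Q$ is arbitrarily close to a fixed subspace of $\Hh^{1,1}(X',\R)$ of signature $(1,2)$ containing $\lambda$. The square of an integral class in $N$ is a square modulo $\ell$, so it does not lie in $[-C,-1]$. Let $Y$ be a small deformation of $X'$ with $\NS(Y)_\Q=N$. By Corollary~\ref{cor:nontransverse}, $\varphi$ lifts with target $(Y,B')$.

By \ref{T2}, the K\"ahler cone of $Y$ is its positive cone. By \ref{T3} and \ref{T4}, automorphisms of $Y$ induce an arithmetic subgroup of $\SO(N)$, which is Zariski dense. So there is an automorphism $u$ such that $\mu=u_*B'-B'$ is integral and $u_*\lambda\notin\Q\lambda$. The operator $\varphi^{-1}\circ\exp(-\mu)\circ u_*\circ\varphi$ lifts. It is transverse because $(u_*\lambda.\lambda)\neq0$, as $N$ contains no isotropic plane.
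\end{proof}

\begin{lem}\label{lem:factor}
Suppose that $\varphi\colon\Hh(X)\to\Hh(X')$ lifts somewhere, and that some transverse operator $\theta$ with source $\Hh(X')$ lifts somewhere. Then $\varphi$ is a product of at most two transverse operators that lift somewhere.
\end{lem}
\begin{proof}
We may assume that $\varphi$ lifts on $(X,B)$ and $(X',B')$ and that $\tphi(f)=\lambda+sf$. Let $h$ be an integral ample class on $X'$. The space $\langle\lambda,h\rangle^\perp$ has dimension at least $3$. By Corollary~\ref{cor:nontransverse}, we may therefore deform $X'$, keeping $\lambda$ and $h$ algebraic, so that its period contains no non-zero rational vector. Then $\rho(X')$ is not maximal. By Kronecker's theorem, $\Hh^2(X',\Z)$ has dense image in $\Hh^{0,2}(X')$.

Let $A$ be the first entry of the data of $\theta$. Choose an integral class $\mu$ such that $(A+\mu)^{0,2}$ is close to $(B')^{0,2}$. Adding a multiple of $h$ to $\mu$, we arrange that $(A+\mu.\lambda)\neq s$. This is possible because either $(h.\lambda)\neq0$, or $\lambda=0$ and $s\neq0$. By Corollary~\ref{cor:nontransverse}, $\varphi$ lifts with target $(X',A+\mu)$.

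The operator $\theta_1=\theta\circ\exp(-\mu)$ is transverse and lifts somewhere. Its data begin with $A+\mu$. By \ref{T1} and \ref{T2}, its target has a model for which $\theta_1$ satisfies the hypotheses of Proposition~\ref{prop:transverse}. So $\theta_1$ lifts with source $(X',A+\mu)$, and $\theta_1\varphi$ lifts somewhere. The latter is transverse, since
\[ (\tphi(f).\exp(A+\mu)e)=(A+\mu.\lambda)-s\neq0. \]
Now write $\varphi=\theta_1^{-1}\circ(\theta_1\varphi)$.
\end{proof}

\begin{prop}\label{prop:somewhere}
Let $X$ be flexible. Then every derived parallel transport operator with source $\Hh(X)$ lifts somewhere, and one of them is transverse.
\end{prop}
\begin{proof}
Call a deformation class \emph{good} if it is the source of a transverse operator that lifts somewhere. By Lemma~\ref{lem:exists}, the source and the target of a non-filtered equivalence are good. By Proposition~\ref{prop:filtered}, a filtered equivalence is standard, so it stays in one deformation class. Hence the class of $X$ is good, and so is every class reached from it by a derived parallel transport operator. By Lemma~\ref{lem:factor}, each such operator is a product of transverse operators that lift somewhere.

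Consider two such factors $\varphi_1\colon\Hh(X_0)\to\Hh(X_1)$ and $\varphi_2\colon\Hh(X_1)\to\Hh(X_2)$, with data $(A_i,A'_i,\psi_i)$. Choose a plane $N\subset\Hh^2(X_1,\Q)$ of signature $(1,1)$ that contains $A'_1-A_2$. Choose a period $t$ whose space of rational $(1,1)$-classes is $N$. By \ref{T1} and \ref{T2}, for a suitable $h\in N$ there are models of $X_0,X_1,X_2$ with periods $\psi_1^{-1}(t),t,\psi_2(t)$ on which $\psi_1^{-1}(h),h,\psi_2(h)$ are ample. Their Picard rank is $2<b_2-2$. With the $B$-fields $A_1,A'_1,A'_2$, both operators are Hodge by Lemma~\ref{lem:data}. They lift by Proposition~\ref{prop:transverse}. So $\varphi_2\varphi_1$ lifts somewhere.

Now let $\varphi=\varphi_k\cdots\varphi_1$ be any product of such factors. For integral $\mu$, put $\theta=\varphi_1\circ\exp(-\mu)$ and $\chi_i=\varphi_i\cdots\varphi_1\theta^{-1}$. The operator $\chi_i$ is transverse if and only if $\exp(A_1+\mu)e$ pairs non-trivially with $(\tphi_i\cdots\tphi_1)^{-1}(f)$. This pairing is a non-zero polynomial in $\mu$. So we can choose $\mu$ such that $\chi_0,\dots,\chi_k$ are all transverse. Starting from $\chi_0=\theta^{-1}$, the previous paragraph shows inductively that each $\chi_i=\varphi_i\chi_{i-1}$ lifts somewhere. It then shows the same for $\varphi=\chi_k\theta$.
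\end{proof}

\subsection{The derived monodromy group}\label{subsect:arith}

\begin{prop}\label{prop:arith}
If $X$ is flexible, then $\DMon(X)\cap G(X)$ is an arithmetic subgroup of $G(X)$.
\end{prop}
\begin{proof}
The bundle $E$ underlying a twisted kernel defines a class in topological K-theory. Hence $\DMon(X)$ preserves the lattice of Mukai vectors of topological K-theory classes in $\Hh(X)$. So $\Sigma=\DMon(X)\cap G(X)$ lies in an arithmetic subgroup, and in particular it is discrete.

Let $\theta\colon\Hh(X)\to\Hh(X')$ be a transverse derived parallel transport operator. The group $\Sigma$ contains $\exp\Hh^2(X,\Z)$ and $\theta^{-1}\exp\bigl(\Hh^2(X',\Z)\bigr)\theta$. These are lattices in the unipotent radicals of two opposite parabolic subgroups. Thus $\Sigma$ is Zariski dense.

The group $G(X)(\R)$ is almost simple, of real rank $\min(4,b_2-2)\geq3$. Benoist and Miquel \cite[Thm.~1.1]{BM20} show that a discrete Zariski dense subgroup of such a group is a lattice if it contains a lattice in the unipotent radical of a proper parabolic subgroup. So $\Sigma$ is a lattice, and it has finite index in the arithmetic group that contains it.
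\end{proof}

Let $(X,B)$ be a twisted hyperk\"ahler variety with $X$ flexible. For $\nu\in\NS(X)_\Q$, let $\epsilon_\nu\in\g(X)$ be given by $f\mapsto\nu$, $\mu\mapsto(\mu.\nu)e$, $e\mapsto0$. Set
\[ \Theta_\nu=\exp(B)\exp(\epsilon_\nu)\exp(-B)\in G(X). \]
It fixes the twisted period, so it is Hodge. By Proposition~\ref{prop:arith}, $\Theta_\nu\in\DMon(X)$ for all $\nu$ in a sublattice $N_0\subset\NS(X)$ of finite index.

Assume $(\nu.\nu)\neq0$. Then $\Theta_\nu$ is transverse, because
\begin{equation}\label{eq:Theta} \exp(\epsilon_\nu)f=f+\nu+\tfrac12(\nu.\nu)e. \end{equation}
Its similitude $\psi$ is the map $\langle f,\exp(-\epsilon_\nu)f\rangle^\perp\to\langle f,\exp(\epsilon_\nu)f\rangle^\perp$ induced by $\exp(\epsilon_\nu)$, where both sides are identified with $f^\perp/\Q f=\Hh^2(X,\Q)$. This map fixes $\nu^\perp$ and sends $\nu-2f$ to $-\nu-2f$. So for $(\nu.\nu)<0$, the similitude $\psi$ is the reflection $r_\nu$ in $\nu$.

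\subsection{Conclusion}\label{subsect:conclusion}

It remains to remove the condition on ample classes from Proposition~\ref{prop:transverse}.

\begin{lem}\label{lem:walls}
Let $(X,B)$ be a twisted hyperk\"ahler variety with $X$ flexible and $\rho(X)<b_2(X)-2$. Let $(Y,g)$ be a model of $X$ with the same period. Then $g$ lifts to an equivalence $\Db(X,B)\simeq\Db(Y,gB)$.
\end{lem}
\begin{proof}
If $\rho(X)=1$, this follows from \ref{T3}. Assume $\rho(X)\geq2$. Call two models $(Y_1,g_1)$ and $(Y_2,g_2)$ with the period of $X$ \emph{linked} if $g_2g_1^{-1}$ lifts to an equivalence $\Db(Y_1,g_1B)\simeq\Db(Y_2,g_2B)$. This is an equivalence relation.

For $\nu\in N_0$ of negative square, put $U_\nu=r_\nu(\Amp X)$. If the ample cone of a model $(Y,g)$ meets $U_\nu$, then $g\circ\Theta_\nu$ lifts to an equivalence $\Db(X,B)\simeq\Db(Y,gB)$, by Propositions~\ref{prop:somewhere} and~\ref{prop:transverse}. Hence all models whose ample cones meet $U_\nu$ are linked to each other.

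The open sets $U_\nu$ cover the positive cone of $\NS(X)_\R$. Indeed, given $\omega$ in this cone, choose a real ample class $h\neq\omega$ with the same square. The class $h-\omega$ has negative square, and its reflection maps $\omega$ to $h$. Now approximate the line through $h-\omega$ by a rational line.

By \ref{T2}, every non-empty intersection $U_\nu\cap U_{\nu'}$ meets the ample cone of some model. Since the positive cone is connected, all models are linked.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:image}]
The realization of an equivalence is a Hodge derived parallel transport operator. Conversely, let $\varphi$ be such an operator. Under either hypothesis, $X$ is flexible, and hence so is $X'$. The two varieties have the same $b_2$. They also have the same Picard rank, since $\tphi$ matches the rational vectors orthogonal to the twisted periods.

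First let $\varphi$ be transverse, with similitude $\psi$. By \ref{T2}, there is a model $(Y,g)$ of $X'$ with the period of $X'$ whose ample cone meets $\psi(\Amp X)$. Then $g\varphi$ lifts by Propositions~\ref{prop:somewhere} and~\ref{prop:transverse}, and $g$ lifts by Lemma~\ref{lem:walls}. So $\varphi$ lifts.

Otherwise $\tphi^{-1}(f)=\exp(B)(\lambda+sf)$ with $\lambda\in\NS(X)_\Q$ and $(\lambda,s)\neq(0,0)$. Choose $\nu\in N_0$ with
\[ (\nu.\nu)\neq0\quad\text{and}\quad(\nu.\lambda)-\tfrac s2(\nu.\nu)\neq0. \]
By \eqref{eq:Theta}, both $\Theta_\nu$ and $\varphi\Theta_\nu$ are transverse. They are Hodge, so they lift by the first case. Hence $\varphi$ lifts. Corollary~\ref{cor:image} is the case $(X',B')=(X,B)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arith}]
The first assertion is Proposition~\ref{prop:arith}. The images of $\DMon(X)\cap G(X)$ and of $\mathrm O(\Lambda)$ in $\mathrm{PO}(\tH(X))$ are both arithmetic, so they are commensurable. Thus a finite index subgroup of the Hodge isometries of $\Lambda$ is induced by elements of $\DMon(X)$. These elements are Hodge by \S\ref{subsect:LLV}, and they lift by Corollary~\ref{cor:image}.
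\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
A hyperk\"ahler variety with $b_2\geq5$ has finitely many birational hyperk\"ahler models \cite{MY15,AV20}. So it suffices to bound the number of birational classes. By \ref{T3}, two varieties related by a standard Hodge operator are birational. This settles the case where $X$ is not flexible.

Let $X$ be flexible, and let $N\subset\tH(X)$ be the space of rational vectors orthogonal to the twisted period. An equivalence $\Db(X,B)\simeq\Db(Y,B_Y)$ with realization $\varphi$ determines the isotropic line $\Q\tphi^{-1}(f)\subset N$. By Proposition~\ref{prop:arith}, the Hodge elements of $\DMon(X)$ induce a group containing an arithmetic subgroup of $\SO(N)$. So they have finitely many orbits on isotropic lines in $N$.

If $Y_1$ and $Y_2$ give lines in the same orbit, there is a filtered Hodge derived parallel transport operator $\Hh(Y_1)\to\Hh(Y_2)$. It lifts somewhere by Proposition~\ref{prop:somewhere}, so it is standard by Proposition~\ref{prop:filtered}. Hence $Y_1$ and $Y_2$ are birational.
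\end{proof}

\begin{thebibliography}{MSYZ25}

\bibitem[AH62]{AH62} M.~Atiyah and F.~Hirzebruch. The Riemann--Roch theorem for analytic embeddings. \textit{Topology}, 1:151--166, 1962.

\bibitem[AV15]{AV15} E.~Amerik and M.~Verbitsky. Rational curves on hyperk\"ahler manifolds. \textit{Int.\ Math.\ Res.\ Not.}, (23):13009--13045, 2015.

\bibitem[AV17]{AV17} E.~Amerik and M.~Verbitsky. Construction of automorphisms of hyperk\"ahler manifolds. \textit{Compos.\ Math.}, 153:1610--1621, 2017.

\bibitem[AV20]{AV20} E.~Amerik and M.~Verbitsky. Collections of parabolic orbits in homogeneous spaces, homogeneous dynamics and hyperk\"ahler geometry. \textit{Int.\ Math.\ Res.\ Not.}, (1):25--38, 2020.

\bibitem[Bec23]{Bec23} T.~Beckmann. Derived categories of hyper-K\"ahler manifolds: extended Mukai vector and integral structure. \textit{Compos.\ Math.}, 159:109--152, 2023.

\bibitem[BF03]{BF03} R.-O.~Buchweitz and H.~Flenner. A semiregularity map for modules and applications to deformations. \textit{Compos.\ Math.}, 137:135--210, 2003.

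\bibitem[Blo10]{Blo10} J.~Block. Duality and equivalence of module categories in noncommutative geometry. In \textit{A celebration of the mathematical legacy of Raoul Bott}, pp.~311--339. Amer.\ Math.\ Soc., 2010.

\bibitem[BM20]{BM20} Y.~Benoist and S.~Miquel. Arithmeticity of discrete subgroups containing horospherical lattices. \textit{Duke Math.\ J.}, 169:1485--1539, 2020.

\bibitem[Bor72]{Bor72} A.~Borel. Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem. \textit{J.\ Differential Geom.}, 6:543--560, 1972.

\bibitem[C\u{a}l00]{Cal00} A.~C\u{a}ld\u{a}raru. \textit{Derived categories of twisted sheaves on Calabi--Yau manifolds}. Ph.D.\ thesis, Cornell University, 2000.

\bibitem[C\u{a}l05]{Cal05} A.~C\u{a}ld\u{a}raru. The Mukai pairing. II. The Hochschild--Kostant--Rosenberg isomorphism. \textit{Adv.\ Math.}, 194:34--66, 2005.

\bibitem[CRV12]{CRV12} D.~Calaque, C.~Rossi, and M.~Van den Bergh. C\u{a}ld\u{a}raru's conjecture and Tsygan's formality. \textit{Ann.\ of Math.\ (2)}, 176:865--923, 2012.

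\bibitem[CS07]{CS07} A.~Canonaco and P.~Stellari. Twisted Fourier--Mukai functors. \textit{Adv.\ Math.}, 212:484--503, 2007.

\bibitem[DWZ26]{DWZ26} W.~Donovan, C.~Wang, and N.~Zhang. D-equivalence conjecture for hyperk\"ahler varieties of generalized Kummer type. arXiv:2611.04118.

\bibitem[HaS26]{HaS26} M.~Hartlieb and S.~Shah. Equivalences via twisted hyperholomorphic sheaves from transverse Lagrangian fibrations. arXiv:2608.13403.

\bibitem[HMS09]{HMS09} D.~Huybrechts, E.~Macr\`i, and P.~Stellari. Derived equivalences of K3 surfaces and orientation. \textit{Duke Math.\ J.}, 149:461--507, 2009.

\bibitem[HN11]{HN11} D.~Huybrechts and M.~Nieper-Wi{\ss}kirchen. Remarks on derived equivalences of Ricci-flat manifolds. \textit{Math.\ Z.}, 267:939--963, 2011.

\bibitem[HS05]{HS05} D.~Huybrechts and P.~Stellari. Equivalences of twisted K3 surfaces. \textit{Math.\ Ann.}, 332:901--936, 2005.

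\bibitem[HS06]{HS06} D.~Huybrechts and P.~Stellari. Proof of C\u{a}ld\u{a}raru's conjecture. In \textit{Moduli spaces and arithmetic geometry}, pp.~31--42. Math.\ Soc.\ Japan, 2006.

\bibitem[Huy99]{Huy99} D.~Huybrechts. Compact hyperk\"ahler manifolds: basic results. \textit{Invent.\ Math.}, 135:63--113, 1999. Erratum: 152:209--212, 2003.

\bibitem[Huy06]{Huy06} D.~Huybrechts. \textit{Fourier--Mukai transforms in algebraic geometry}. Oxford University Press, 2006.

\bibitem[KK23]{KK23} G.~Kapustka and M.~Kapustka. Constructions of derived equivalent hyper-K\"ahler fourfolds. Preprint, 2023.

\bibitem[LL97]{LL97} E.~Looijenga and V.~Lunts. A Lie algebra attached to a projective variety. \textit{Invent.\ Math.}, 129:361--412, 1997.

\bibitem[LO15]{LO15} M.~Lieblich and M.~Olsson. Fourier--Mukai partners of K3 surfaces in positive characteristic. \textit{Ann.\ Sci.\ \'Ec.\ Norm.\ Sup\'er.\ (4)}, 48:1001--1033, 2015.

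\bibitem[Loo21]{Loo21} E.~Looijenga. Teichm\"uller spaces and Torelli theorems for hyperk\"ahler manifolds. \textit{Math.\ Z.}, 298:261--279, 2021.

\bibitem[Mar11]{Mar11} E.~Markman. A survey of Torelli and monodromy results for holomorphic-symplectic varieties. In \textit{Complex and differential geometry}, pp.~257--322. Springer, 2011.

\bibitem[Mar24]{Mar24} E.~Markman. Rational Hodge isometries of hyper-K\"ahler varieties of $K3^{[n]}$ type are algebraic. \textit{Compos.\ Math.}, 160:1261--1303, 2024.

\bibitem[MSYZ25]{MSYZ25} D.~Maulik, J.~Shen, Q.~Yin, and R.~Zhang. The D-equivalence conjecture for hyper-K\"ahler varieties via hyperholomorphic bundles. \textit{Invent.\ Math.}, 241, 2025.

\bibitem[MY15]{MY15} E.~Markman and K.~Yoshioka. A proof of the Kawamata--Morrison cone conjecture for holomorphic symplectic varieties of $K3^{[n]}$ or generalized Kummer deformation type. \textit{Int.\ Math.\ Res.\ Not.}, (24):13563--13574, 2015.

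\bibitem[Per26]{Per26} A.~Perry. The semiregularity theorem for equivariant noncommutative varieties. arXiv:2604.00511.

\bibitem[Rat91]{Rat91} M.~Ratner. Raghunathan's topological conjecture and distributions of unipotent flows. \textit{Duke Math.\ J.}, 63:235--280, 1991.

\bibitem[Rei19]{Rei19} E.~Reinecke. Autoequivalences of twisted K3 surfaces. \textit{Compos.\ Math.}, 155:912--937, 2019.

\bibitem[Rie24]{Rie24} W.~Rienks. On the deformation theory of Fourier--Mukai transforms between Calabi--Yau varieties. arXiv:2408.06188.

\bibitem[Sha91]{Sha91} N.~Shah. Uniformly distributed orbits of certain flows on homogeneous spaces. \textit{Math.\ Ann.}, 289:315--334, 1991.

\bibitem[Tae23]{Tae23} L.~Taelman. Derived equivalences of hyperk\"ahler varieties. \textit{Geom.\ Topol.}, 27:2649--2693, 2023.

\bibitem[Tod09]{Tod09} Y.~Toda. Deformations and Fourier--Mukai transforms. \textit{J.\ Differential Geom.}, 81:197--224, 2009.

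\bibitem[Ver96]{Ver96} M.~Verbitsky. Cohomology of compact hyperk\"ahler manifolds and its applications. \textit{Geom.\ Funct.\ Anal.}, 6:601--611, 1996.

\bibitem[Ver13]{Ver13} M.~Verbitsky. Mapping class group and a global Torelli theorem for hyperk\"ahler manifolds. \textit{Duke Math.\ J.}, 162:2929--2986, 2013. Errata: 169:1037--1038, 2020.

\bibitem[Ver15]{Ver15} M.~Verbitsky. Ergodic complex structures on hyperk\"ahler manifolds. \textit{Acta Math.}, 215:161--182, 2015.

\bibitem[Ver17]{Ver17} M.~Verbitsky. Ergodic complex structures on hyperk\"ahler manifolds: an erratum. arXiv:1708.05802.

\bibitem[Yu26]{Yu26} H.~Yu. Autoduality of compactified Pryms for \'etale double covers of curves with planar singularities. arXiv:2605.29432.

\bibitem[Zha25]{Zha25} R.~Zhang. A twisted derived category of hyper-K\"ahler varieties of $K3^{[n]}$-type. arXiv:2502.02143.

\end{thebibliography}
\end{document}
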